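\documentclass[12pt]{amsart}
\usepackage[textwidth=420pt,marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand\O{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cX{\mathcal X}
\newcommand\sR{\mathscr R}
\newcommand\sP{\mathscr P}
\newcommand\PP{\mathbb P}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Mb{\overline M}
\newcommand\To{\longrightarrow}
\renewcommand\div{\operatorname{div}}
\newcommand\pr{\operatorname{pr}}
\newcommand\rk{\operatorname{rank}}
\newcommand\Ob{\operatorname{Ob}}
\newcommand\At{\operatorname{At}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Spec{\operatorname{Spec}}
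\newcommand\Hilb{\operatorname{Hilb}}
\begin{document}
\title[The reduced MNOP conjecture]{Reduced classes and the MNOP conjecture for local surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the MNOP conjecture for Kool and Thomas's reduced invariants of the canonical bundle of a projective surface. It holds in all genera, for all primary insertions, with no ampleness assumption. Their transversality hypothesis can be dropped too: it is enough that the curves being counted are not supported in canonical divisors.

As an application, we compute the reduced Gromov-Witten invariants of linear systems of reduced curves by universal polynomials, the first of which is G\"ottsche's.

The proof builds a substitute for the twistor family by surgery on the surface, and applies Pardon's theorem to it.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

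\subsection*{Motivation}
Let $S$ be a smooth complex projective surface, $\beta\in H^2(S,\Z)$ a nonzero class, and $X$ the total space of $K_S$, whose fibres are scaled by $T=\C^*$. Holomorphic 2-forms on $S$ force most curve counting invariants of $S$ and $X$ to vanish. Kool and Thomas \cite{KT1} obtain nontrivial \emph{reduced} invariants by taking $H^2(\O_S)$ out of the obstruction spaces. For stable pairs on $S$ they assume that
\begin{equation}\label{c1}
H^2(L)=0\ \text{ for every effective $L$ with }c_1(L)=\beta.
\end{equation}
For stable maps, and for stable pairs on $X$, they make the stronger assumption that
\begin{equation}\label{c2}
\cup\,\beta\colon H^1(T_S)\To H^2(\O_S)\ \text{ is onto}.
\end{equation}

The reduced, $T$-localised form of the MNOP conjecture \cite{MNOP,PT1} predicts that the two theories of $X$ agree under the substitution $-q=e^{iu}$. Theorems 5.3 and 5.4 of \cite{KT1} verify one coefficient of this prediction. There $L$ is $(2\delta+1)$-very ample with $H^1(L)=0$, insertions cut the curves down to a general $\PP^\delta\subset|L|$, and the term of lowest genus on each side is shown to count $\delta$-nodal curves.

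Pardon \cite{Par} has since proved the ordinary MNOP conjecture for Calabi-Yau 3-folds, and for families of them. Now reduced invariants should be the ordinary invariants of a \emph{twistor family}: a deformation of $S$ transverse to the locus where $\beta$ has type $(1,1)$ \cite{BL}. When there is such a family, Pardon's theorem can be applied to it. Oberdieck and Pandharipande \cite{OP} use his theorem in this way for K3 and abelian surfaces. For earlier results on K3 surfaces see \cite{MPT,PT2}, and for toric surfaces, where there is nothing to reduce, see \cite{MOOP}.

In general there is no twistor family. Condition \eqref{c2} provides one only to first order, and Pardon's topological argument does not see an Artinian base. Moreover, if $h^{0,2}(S)>0$ then \eqref{c2} fails for all multiples of $K_S$. So it excludes every curve on a very general surface of degree at least $5$ in $\PP^3$.

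\subsection*{Our results}\ \smallskip

\noindent\textbf{Threefolds.}
In place of \eqref{c2} we use a condition on an individual curve $D\subset S$:
\begin{equation}\label{c3}
\text{no nonzero holomorphic 2-form vanishes on the whole support of }D.
\end{equation}
It defines an open subset $H^\circ$ of the Hilbert scheme $H$ of curves in class $\beta$. Reduced classes exist over $H^\circ$, so any compactly supported cohomology class $\gamma$ on $H^\circ$ gives residue invariants $\sR^\bullet_{g,\beta}(\gamma)$ and $\sP_{n,\beta}(\gamma)$ of $X$. These count possibly disconnected stable maps and stable pairs respectively. Our main result, Theorem \ref{main}, is that for \emph{every} $S$, $\beta$ and $\gamma$,
$$
\sum_g\sR^\bullet_{g,\beta}(\gamma)\,u^{2g-2}\ =\ \sum_n\sP_{n,\beta}(\gamma)\,q^n,\qquad -q=e^{iu},
$$
the right hand side being a rational function of $q$.

Under \eqref{c2} we have $H^\circ=H$, the reduced classes are those of \cite{KT1}, and $\gamma$ can be any product of primary insertions. So this proves the whole conjecture, including the contributions of multiple covers and of pairs thickened out of $S$. Theorem \ref{conn} is the version for connected curves.

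Condition \eqref{c3} is exactly what makes the semi-regularity map of a stable map surjective. It cannot be replaced by \eqref{c1}, under which a reduced obstruction theory for stable maps need not exist (Remark \ref{sharp}).\medskip

\noindent\textbf{Severi degrees.}
Kool and Thomas proposed that G\"ottsche's polynomials \cite{Got} should govern virtual counts of nodal curves without ampleness. They proved this for stable pairs on $S$ in \cite{KT2}; see \cite{DG} for further results on that side. Theorem \ref{gott} proves it for stable maps, and computes all higher genera as well. We assume only \eqref{c1} and that the linear system cut out by the insertions consists of reduced curves. Without the last assumption the statement is false.

In particular, if disconnected curves are allowed, \cite[Theorem 5.3]{KT1} holds for $\delta$-very ample rather than $(2\delta+1)$-very ample line bundles, and under \eqref{c1} rather than \eqref{c2}.\medskip

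\noindent\textbf{Method.}
Even if $S$ is rigid, we can cut a small bidisc out of it and glue it back by $(x,y)\mapsto(x,y+c/x)$. This deforms the complement of a solid torus. The semi-regularity map takes the obstruction to carrying a curve along to a residue, which evaluates 2-forms where the curve meets $\{x=0\}$. So for a curve satisfying \eqref{c3}, surgery on $h^{0,2}(S)$ bidiscs acts like a twistor family.

Other curves in the same class run into the solid tori, so each surgery must be switched off before that happens. We arrange this over a product of nodal curves, and show that the virtual cycle of the resulting family is the reduced cycle.

Several ingredients are borrowed. Regluing near a transverse divisor, piecewise analytic parameters, and the ``graph trick'' which ties the parameters to the curve are all used in \cite{Par}, there to achieve transversality. So is the passage from residues to integrals in families. The reduced classes come from Kiem and Li's theory of cosections \cite{KL}; see also \cite{Pri}. Conditions like \eqref{c3} go back to Lee's family invariants \cite{Lee}. What is new is the twistor family of Section \ref{twistor} and its comparison with the reduced theory.\medskip

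\noindent\textbf{Organisation.}
Section \ref{red} constructs the reduced classes. In Section \ref{invts} we define the invariants, state the main theorem and dispose of the torus action. The twistor family is built in Section \ref{twistor} and used in Section \ref{corr} to prove the theorem. Nodal curves are treated in Section \ref{nodal}.

\subsection*{Notation}
Homology, cohomology and Chow groups have rational coefficients.\medskip

\begin{tabular}{ll}
$V,\ W,\ r$ & a subspace of $H^0(K_S)$, its dual and its dimension\\
$H\supset H^\circ$ & $\Hilb_\beta(S)$ and its open subset \eqref{Hcirc}\\
$\pr\colon X\to S$ & a disjoint union of $l$ copies of $K_S$; usually $l=1$\\
$t$ & the equivariant parameter of $T=\C^*$\\
$Z$ & the space of compact 1-cycles in $X$ lying over $H^\circ$\\
$M$ & a moduli space of stable maps or pairs lying over $H^\circ$\\
$C\subset E_1$ & its Behrend-Fantechi cone\\
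$Y^{(d)}$ & the bundle over $\PP^d$ associated to a $T$-space $Y$\\
$\cS\to B=A\times W$ & the twistor family of Section \ref{family}\\
$h$ & the arithmetic genus of curves in class $\beta$
\end{tabular}

\section{Reduced classes}\label{red}

\subsection{Curves and their divisors}
It is no harder to reduce with respect to only some of the 2-forms. So fix a subspace $V\subset H^0(K_S)$ of dimension $r$. Its dual $W$ is a quotient of $H^2(\O_S)$. The choice $V=H^0(K_S)$ gives the theory of the Introduction, and $V=0$ gives the ordinary theory. In $H:=\Hilb_\beta(S)$ set
\begin{equation}\label{Hcirc}
H^\circ:=\{D\colon\text{no }0\ne\sigma\in V\text{ vanishes on the whole support of }D\}.
\end{equation}
This is Zariski open. Indeed, if $k$ bounds the multiplicities of all $D\in H$, its complement is the projection of the closed set $\{\sigma^k|_D=0\}\subset H\times\PP(V)$.

\begin{lemma}\label{all}
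If the composition of $\cup\,\beta\colon H^1(T_S)\to H^2(\O_S)$ with $H^2(\O_S)\to W$ is onto, then $H^\circ=H$. In particular this holds under \eqref{c2}.
\end{lemma}

\begin{proof}
Suppose $\sigma\in V$ vanishes on the support of $D\in H$. For any Dolbeault class $\kappa\in H^1(T_S)$ we have
$\int_S(\kappa\cup\beta)\wedge\sigma=\pm\int_D\kappa\lrcorner\,\sigma=0$.
So $\sigma$ annihilates $W$.
\end{proof}

Let $\pr\colon X\to S$ be the disjoint union of $l\ge1$ copies of $K_S$.\footnote{We need $l>1$ only for the connected invariants of Section \ref{connsec}.} Let $Z$ be the space of compact effective 1-cycles $z$ on $X$ whose divisor $\div z:=\pr_*z$ lies in $H^\circ$. It is open in a finite union of Chow varieties of the projective completion $\overline X$.

Throughout, $M$ denotes one of the following moduli spaces, restricted to the objects whose cycle lies in $Z$:
\begin{itemize}
\item the space $\Mb^\bullet_g$ of unmarked stable maps $f\colon\Sigma\to X$, where $\chi(\O_\Sigma)=1-g$ and $\Sigma$ may be disconnected, but no connected component is contracted;
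\item the space $P_n$ of stable pairs $I^\bullet=\{\O_X\to F\}$ with $\chi(F)=n$.
\end{itemize}
The maps $M\to Z$ and $\div\colon M^T\to H^\circ$ are proper. The standard perfect obstruction theory $E^\bullet$ of $M$ \cite{BF,PT1} is $T$-equivariant of virtual dimension $0$. Choose an equivariant resolution $(E^\bullet)^\vee=\{E_0\to E_1\}$ by vector bundles, and let $C\subset E_1$ be the cone of \cite{BF}. The quotient $[C/E_0]$ is the intrinsic normal cone of $M$.

\subsection{Semi-regularity}
Each $\sigma\in V$ pulls back to a $T$-invariant 2-form on $\overline X$, and defines a cosection $\theta_\sigma$ of the obstruction sheaf $\Ob$ of $M$ \cite[Sections 2.2, 2.3]{KT1}. For a stable map it is induced by
$$
H^1(f^*T_X)\To H^1(\omega_\Sigma)\To\C,\qquad \xi\longmapsto\sigma(\xi,df(\,\cdot\,)).
$$
For a stable pair it is given in terms of the Atiyah class by
$$
\Ext^2(I^\bullet,I^\bullet)_0\To\C,\qquad \xi\longmapsto\int_{\overline X}\operatorname{tr}\big(\xi\circ\At(I^\bullet)\big)\wedge\sigma.
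$$
Together they form the $T$-invariant semi-regularity map $\theta\colon\Ob\to W\otimes\O_M$.

\begin{lemma}\label{surj}
The map $\theta$ is surjective.
\end{lemma}

\begin{proof}
Fix a point of $M$, with divisor $D\in H^\circ$, and $0\ne\sigma\in V$. We must show that $\theta_\sigma\ne0$ at this point.

For a stable map, $\theta_\sigma$ is Serre dual to the section $\sigma(\,\cdot\,,df(\,\cdot\,))$ of $f^*\Omega_X\otimes\omega_\Sigma$. Some component of $\Sigma$ covers a component of $D$ on which $\sigma\not\equiv0$, and the section is nonzero at its general point.

For a stable pair, consider $\At(I^\bullet)\wedge\sigma\in\Ext^1(I^\bullet,I^\bullet\otimes K_{\overline X})$. Its trace vanishes because $c_1(I^\bullet)=0$. So if $\theta_\sigma=0$, this class is zero by Serre duality. Pick an affine open $S_0\subset S$ which meets $D$, on which $\sigma$ has no zeros, and over which $\O_X\to F$ is onto. On one of the copies of $K_{S_0}=S_0\times\C_z$, the complex $I^\bullet$ is the ideal $J$ of a nonempty curve which is finite over $S_0$.

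There the vanishing of $\At(J)\wedge\sigma$ says that $J$ has a connection $\nabla$ along $\partial_z$. The difference $\nabla-\partial_z\colon J\to\O$ is $\O$-linear. As the curve has codimension 2, it is multiplication by a function, so $\partial_zJ\subset J$. But $J$ contains a monic polynomial in $z$. Differentiating it repeatedly gives $1\in J$, a contradiction.
\end{proof}

\subsection{The reduced cycle}
By Lemma \ref{surj} the kernel $E_1^{red}$ of $E_1\to\Ob\to W\otimes\O_M$ is a vector bundle. Kiem and Li \cite[Section 4]{KL} prove that every cosection vanishes on the support of $C$. So we can intersect the cycle $[C]$ with the zero section of $E_1^{red}$, and define
\begin{equation}\label{segre}
[M]^{red}:=0^!_{E_1^{red}}[C]=\big\{c(E_1)\cap s(C)\big\}_r\ \in\ A^T_r(M).
\end{equation}
The second equality is \cite[Example 4.1.8]{Ful}, since $c(E_1^{red})=c(E_1)$. Because $\theta$ is invariant, it is still surjective on the fixed part of $\Ob|_{M^T}$, and the same recipe defines $[M^T]^{red}$.

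By Siebert's formula \cite[Theorem 4.6]{Sie}, $c(E_1)\cap s(C)$ depends only on the moduli space and the total Chern class of its obstruction theory. Removing a trivial bundle changes neither. So for $V=H^0(K_S)$ our classes agree with those of \cite{KT1}, including those of its Appendix, wherever both are defined.

\begin{lemma}\label{loc}
With $\iota\colon M^T\hookrightarrow M$ the inclusion, we have
$$
[M]^{red}=\iota_*\frac{[M^T]^{red}}{e(N^{vir})}\quad\text{in }A^T_*(M)[t^{-1}].
$$
\end{lemma}

\begin{proof}
For $r=0$ this is \cite{GP}. Chang, Kiem and Li \cite[Section 3]{CKL} prove the same formula for virtual cycles localised by a $T$-invariant cosection. Apply this to $M\times V$, with the cosection which is $\theta_\sigma$ over $M\times\{\sigma\}$. It degenerates exactly on $M\times\{0\}$.

Following \cite[Section 2]{KL}, compute the localised cycle by blowing up $0\in V$. The cosection becomes a surjection $E_1\to\O_{\PP(V)}(1)$, whose kernel is an extension of $\Omega_{\PP(V)}(1)$ by $E_1^{red}$. We intersect the cone with the zero section of this kernel, and then with minus the exceptional divisor. The result is
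$$
-\Big(\int_{\PP(V)}c_{r-1}\big(\Omega_{\PP(V)}(1)\big)\Big)[M]^{red}=(-1)^r[M]^{red}.
$$
The same calculation applies to $M^T$, so the signs cancel.
\end{proof}

\begin{remark}\label{sharp}
If $\sigma$ vanishes on the image of a stable map then $\theta_\sigma=0$ there, so Lemma \ref{surj} fails over $H\setminus H^\circ$. In general no other construction can repair this. Let $S$ be minimal of general type, with a smooth canonical curve of genus $k$. Then $\beta=2K_S$ satisfies \eqref{c1}. By \cite[Section 10]{LP}, the degree of $[\Mb_{2k-1}(S,\beta)]^{vir}$ is a sum of terms $\pm\frac12$, one for each of the $2^{2k}-1$ connected \'etale double covers of the curve. It is therefore nonzero.

On the other hand, for any perfect obstruction theory $c(E_1)\cap s(C)$ vanishes below the virtual dimension. So by Siebert's formula $\Mb_{2k-1}(S,\beta)$ has no perfect obstruction theory obtained by removing a nonzero trivial bundle from the usual obstructions.
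\end{remark}

\section{Invariants}\label{invts}

\subsection{Reduced residue invariants}
For $\gamma\in H^*_c(H^\circ)$ define
$$
\sR^\bullet_{g,\beta}(\gamma):=\int_{[(\Mb^\bullet_g)^T]^{red}}\frac{\div^*\gamma}{e(N^{vir})}\,,\qquad
\sP_{n,\beta}(\gamma):=\int_{[P_n^T]^{red}}\frac{\div^*\gamma}{e(N^{vir})}\,.
$$
These lie in $\Q\,t^{e-r}$ if $\gamma$ has degree $2e$, and vanish if its degree is odd.

The primary insertion of a class $\omega\in H^*(S)$ is its slant product with the universal cycle. In both theories it is pulled back from $H$, where it is the slant product of $\omega$ with the universal divisor; cf.\ \cite[Section 4]{KT1}. So when $H^\circ=H$ we may take $\gamma$ to be any product of primary insertions.

\begin{theorem}\label{main}
For any $S,\,\beta,\,V,\,l$ and $\gamma\in H^*_c(H^\circ)$, the series $\sum_n\sP_{n,\beta}(\gamma)q^n$ is the Laurent expansion of a rational function of $q$. After substituting $-q=e^{iu}$,
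$$
\sum_n\sP_{n,\beta}(\gamma)\,q^n\ =\ \sum_g\sR^\bullet_{g,\beta}(\gamma)\,u^{2g-2}.
$$
\end{theorem}

The proof is completed in Section \ref{ident}.

\subsection{Residues as integrals in families}
For a $T$-space $Y$ let
$$
Y^{(d)}:=Y\times_T(\C^{d+1}\setminus0)\To\PP^d,
$$
normalised so that $t$ restricts to the hyperplane class. Then $X^{(d)}$ is $l$ copies of the total space of $K_S\boxtimes\O(1)$ over $S\times\PP^d$. It is a family of Calabi-Yau 3-folds over $\PP^d$, and $Z^{(d)},\,M^{(d)}$ are open in its relative spaces of cycles and curves. The equivariant class \eqref{segre} restricts to
\begin{equation}\label{segred}
[M^{(d)}]^{red}=\big\{c\big(E_1^{(d)}\big)\cap s\big(C^{(d)}\big)\big\}_{d+r}.
\end{equation}

\begin{proposition}\label{detor}
Given $\gamma\in H^{2e}_c(H^\circ)$ there exist $d\ge0$ and $\tilde\gamma\in H_c^{2d+2r}(Z^{(d)})$ such that, for all of the moduli spaces $M$ at once,
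$$
\int_{[M^T]^{red}}\frac{\div^*\gamma}{e(N^{vir})}\ =\ t^{e-r}\int_{[M^{(d)}]^{red}}\tilde\gamma.
$$
\end{proposition}

\begin{proof}
Write $H^i_{T,c}(Y)$ for $H^i_c(Y^{(d)})$ with $d\gg i$. There is an exact sequence
$$
H^i_{T,c}(Z)\To H^i_{T,c}(Z^T)\To H^{i+1}_{T,c}(Z\setminus Z^T).
$$
The circle $S^1\subset T$ acts on $Z\setminus Z^T$ with finite stabilisers. So the last group is $H_c^{i+1}\big((Z\setminus Z^T)/S^1\big)$, which vanishes for $i\gg0$.

Fixed cycles lie in the zero sections, so $\div\colon Z^T\to H^\circ$ is proper. Hence for $k\gg0$ the class $t^k\div^*\gamma\in H^*_{T,c}(Z^T)$ extends to a class $\tilde\gamma\in H^{2e+2k}_{T,c}(Z)$. We may assume that $d:=e+k-r\ge0$. By Lemma \ref{loc},
$$
\int_{[M]^{red}}\tilde\gamma\ =\ t^k\int_{[M^T]^{red}}\frac{\div^*\gamma}{e(N^{vir})}\,.
$$
The left hand side lies in $H_T^{2d}(pt)=\Q\,t^d$. Restricting to $\PP^d$ shows that its coefficient is the integral of $\tilde\gamma|_{Z^{(d)}}$ over $[M^{(d)}]^{red}$.
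\end{proof}

\section{A twistor family by surgery}\label{twistor}

From now on we use the analytic topology. In this section we fix a compact subset $K\subset H^\circ$ and a norm on $W$.

\subsection{Bidiscs}
By a \emph{bidisc} we mean a compact set $Q=\{|x|\le2,\,|y|\le1\}$ inside a holomorphic chart $(x,y)$ of $S$. Its \emph{rim} and \emph{core} are
$$
Q^{rim}:=\{|x|\le2,\,|y|=1\},\qquad Q^{core}:=\{|x|\le1,\,|y|\le1\}.
$$
Write $\sigma=g_\sigma\,dx\wedge dy$ on $Q$. Suppose that $D\in H$ misses the rim, and let $s$ be an equation for $D$ on $Q$. Define $\ell_Q(D)\in W$ by
\begin{equation}\label{ell}
\ell_Q(D)(\sigma):=\frac1{2\pi i}\oint_{|y|=1}g_\sigma(0,y)\,\frac{\partial_ys(0,y)}{s(0,y)}\,dy.
\end{equation}
This is the sum, with multiplicities, of the values of $g_\sigma$ at the points where $D$ meets the disc $\{x=0\}$. It is continuous in $D$.

\begin{lemma}\label{discs}
There exist a finite set $I$, pairwise disjoint bidiscs $Q_{\alpha j}$ and linear forms $\lambda_{\alpha j}$ on $W$ $(\alpha\in I,\ 1\le j\le r)$ with the following property. For $D$ missing the rims of $Q_{\alpha1},\ldots,Q_{\alpha r}$, define
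$$
\Phi_\alpha(D)\colon W\To W,\qquad w\longmapsto\sum_j\lambda_{\alpha j}(w)\,\ell_{Q_{\alpha j}}(D).
$$
Let $U_\alpha\subset H$ be the open set of such $D$ for which $\|\Phi_\alpha(D)-1\|<1$. Then the $U_\alpha$ cover $K$.
\end{lemma}

\begin{proof}
Embed $S$ in projective space and fix $k>\dim H$. An irreducible curve imposes at least $k+1$ conditions on forms of degree $k$. So the forms which vanish on some component of some $D\in H$ have codimension at least 2, and a general pencil avoids them. This gives a rational function $\varphi$ on $S$ which is nonconstant on every component of every $D\in H$.

Take $D\in K$. On a dense open subset of $D_{red}$ the curve $D_{red}$ is smooth, and $\varphi$ is regular and restricts to a local coordinate. Since $D\in H^\circ$, we can pick points $p_1,\ldots,p_r$ of this subset which impose independent conditions on $V$. Let $y_j$ be a local equation for $D_{red}$ at $p_j$, so that $(\varphi,y_j)$ is a chart. After scaling up $y_j$, the chart contains the closed disc $\{\varphi=b_j,\,|y_j|\le1\}$ for all $b_j$ near $\varphi(p_j)$.

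Formula \eqref{ell}, with $x=\varphi-b_j$, defines elements $\ell_j(D',b_j)\in W$ which are continuous in $(D',b_j)$ near $(D,\varphi(p_j))$. At that point they are nonzero multiples of evaluation at $p_j$, so they form a basis of $W$. Let $\lambda_j$ be the dual basis. Then, for all $D'$ in a compact neighbourhood of $D$ and all $b_j$ sufficiently near $\varphi(p_j)$, the curve $D'$ misses the boundaries of the discs and
$$
\Big\|\sum\nolimits_j\lambda_j\otimes\ell_j(D',b_j)-1\Big\|<1.
$$

Cover $K$ by finitely many such neighbourhoods $K_\alpha$, and choose the numbers $b_{\alpha j}$ to be all distinct. The discs are then disjoint. Finally set $x=(\varphi-b_{\alpha j})/\epsilon$. For small $\epsilon$ the resulting bidiscs are disjoint, and the rims of the $Q_{\alpha j}$ miss the compact set $\bigcup_{D'\in K_\alpha}D'$. This rescaling multiplies \eqref{ell} by $\epsilon$, so we divide each $\lambda_{\alpha j}$ by $\epsilon$. Then $K_\alpha\subset U_\alpha$.
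\end{proof}

\subsection{The family}\label{family}
Our base is the reduced space
$$
B:=A\times W,\qquad A:=\big\{(a_\alpha,a'_\alpha)_{\alpha\in I}\in(\C^2)^I\colon a_\alpha a_\alpha'=0\text{ for all }\alpha\big\}.
$$
We write its points as $(a,w)$. Call $\alpha$ \emph{active} at $a$ if $a'_\alpha=0$, and let $B_\alpha\subset B$ be the closed subset where $\alpha$ is active. The holomorphic functions
$$
c_{\alpha j}(a,w):=a_\alpha\lambda_{\alpha j}(w)
$$
vanish identically on the open set $B\setminus B_\alpha$.

We make $\cS\to B$ from one outer piece, and one inner piece for each bidisc:
\begin{align*}
\cS^{out}&:=(S\times B)\setminus\bigcup\nolimits_{\alpha,j}\big(Q_{\alpha j}^{core}\cup Q_{\alpha j}^{rim}\big)\times B_\alpha,\\
\cS^{in}_{\alpha j}&:=\{|x|<2,\,|y|<1\}\times B.
\end{align*}
In the coordinates of $Q_{\alpha j}$, glue
\begin{equation}\label{glue}
(x,y,b)\in\cS^{in}_{\alpha j}\quad\text{to}\quad\Big(x,\ y+\frac{c_{\alpha j}(b)}x,\ b\Big)\in\cS^{out}
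\end{equation}
whenever either
\begin{itemize}
\item $b\notin B_\alpha$, in which case \eqref{glue} means the identity, or
\item $|x|>1$ and $|y+c_{\alpha j}(b)/x|<1$.
\end{itemize}
These are biholomorphisms between open subsets, with disjoint images in $\cS^{out}$.

Their graphs are closed. To see this, take a limit point $\big((x,y,b),(p,b)\big)$ of one graph in $\cS^{in}_{\alpha j}\times\cS^{out}$. If $b\notin B_\alpha$ it clearly lies on the graph. If $b\in B_\alpha$ then $p$ lies in $Q_{\alpha j}$, but not in its core or rim. So $|x|>1$, and by continuity $p=(x,y+c_{\alpha j}(b)/x)$, with second coordinate of modulus less than 1. Again the point is on the graph.

Thus $\cS$ is Hausdorff, and $\cS\to B$ is a holomorphic submersion of relative dimension 2. Over $w=0$ all the $c_{\alpha j}$ vanish, so
\begin{equation}\label{central}
\cS|_{A\times\{0\}}\ \subset\ S\times A
\end{equation}
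is the open subset obtained by deleting the active rims from each fibre.

\subsection{Curves stay over $w=0$}
Let $\Omega\subset H^\circ\times A$ be the set of $(D,a)$ such that $D\in U_\alpha$ for every active $\alpha$, and
$$
\Phi(D,a):=\sum_{\alpha\text{ active}}a_\alpha\Phi_\alpha(D)
$$
is invertible. The first condition is open because being active is a closed condition. Since $a_\alpha=0$ for inactive $\alpha$, the map $\Phi$ is continuous. So $\Omega$ is open.

The next result plays the role of \cite[Lemma 2.1]{KT1}.

\begin{proposition}\label{NL}
Let $(D,a)\in\Omega$, let $R$ be a local Artinian $\C$-algebra, and let $\Spec R\to B$ be a morphism taking the closed point to $(a,0)$. Suppose that $D\subset\cS_{(a,0)}$ extends to a relative effective Cartier divisor $D_R\subset\cS_R$. Then $\Spec R\to B$ factors through $A\times\{0\}$.
\end{proposition}

\begin{proof}
We use induction on the length of $R$. Pick $0\ne\epsilon\in\mathfrak m_R$ with $\epsilon\,\mathfrak m_R=0$, and set $R'=R/(\epsilon)$. By induction the $W$-component of the morphism is $\epsilon w$ for some $w\in W$. We must show that $w=0$.

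By \eqref{central}, $D_{R'}$ is a family of divisors in $S$. Let $o\in H^1(\O_D(D))$ be the obstruction to extending it to $S\times\Spec R$. The connecting homomorphism
$$
\partial\colon H^1(\O_D(D))\To H^2(\O_S)
$$
takes $o$ to the obstruction to extending the line bundle $\O(D_{R'})$. As $\Pic(S)$ is smooth, $\partial o=0$; see \cite[Lecture 23]{Mum}.

Now compute the obstruction to extending $D_{R'}$ to $\cS_R$. Cover $D$ by small open sets, each assigned to an inner or outer piece containing it. Lift the equation of $D_{R'}$ to $R$ on each, and compare the lifts on overlaps. The resulting cocycle differs from the one for $o$ only through the transition maps \eqref{glue}. Over $R$ these are
$$
y\longmapsto y+\epsilon\,a_\alpha\lambda_{\alpha j}(w)/x,
$$
and they alter a local equation $s$ by $\epsilon\,a_\alpha\lambda_{\alpha j}(w)\,x^{-1}\partial_ys$. Since $D_R$ exists, we conclude that
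\begin{equation}\label{obs}
\pm\,o=\sum_{\alpha\text{ active}}\ \sum_ja_\alpha\lambda_{\alpha j}(w)\,\kappa_{\alpha j}.
\end{equation}
Here $\kappa_{\alpha j}\in H^1(\O_D(D))$ is the class of the principal part along $\{x=0\}$ of the meromorphic section $\partial_ys/(xs)$ of $\O_D(D)$ on $Q_{\alpha j}$.

Up to a universal nonzero constant, the Serre pairing of $\partial\kappa_{\alpha j}$ with $\sigma\in V$ is the sum of Grothendieck residues
$$
\sum_{p\,\in\,\{x=s=0\}}\operatorname{Res}_p\frac{g_\sigma\,\partial_ys\ dx\wedge dy}{x\cdot s}\ =\ \ell_{Q_{\alpha j}}(D)(\sigma).
$$
So applying $\partial$ to \eqref{obs} and projecting to $W$ gives $\Phi(D,a)w=0$. Hence $w=0$.
\end{proof}

Fix $d\ge0$ and let
$$
\cX\To B\times\PP^d
$$
be $l$ copies of the total space of $K_{\cS/B}\boxtimes\O(1)$. Its fibres are 3-folds with trivial canonical bundle. Let $\mathcal Z$ be the reduced analytic space of compact 1-cycles in the fibres \cite{Bar}. Let $\mathcal M\to\mathcal Z$ be the relative moduli space of stable maps or pairs, with the same $g$ or $n$ as $M$. Write
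$$
Z_\Omega\subset Z^{(d)}\times A,\qquad M_\Omega\subset M^{(d)}\times A
$$
for the preimages of $\Omega$. By \eqref{central} they are open subspaces of $\mathcal Z|_{w=0}$ and $\mathcal M|_{w=0}$ respectively.

\begin{proposition}\label{iso}
The subset $Z_\Omega$ is open in $\mathcal Z$. The open substack of $\mathcal M$ lying over it is $M_\Omega$, scheme theoretically.
\end{proposition}

\begin{proof}
If $Z_\Omega$ is not open, there is a holomorphic disc $\Delta\to\mathcal Z$, centred at a point $(z,a)\in Z_\Omega$, on which $w\not\equiv0$. The corresponding family of cycles is an effective 2-cycle in $\cX_\Delta$, proper over $\Delta$. Its pushforward to the smooth 3-fold $\cS_\Delta$ is a relative effective Cartier divisor with central fibre $\div z$. By Proposition \ref{NL}, $w$ vanishes to all orders at $0\in\Delta$. This is a contradiction.

It remains to show that $w=0$ in the local rings of $\mathcal M$ over $Z_\Omega$. By Krull's intersection theorem we can test this on Artinian points $\Spec R\to\mathcal M$. Such a point gives a perfect complex $G$ on $\cS_R$, namely $R(\pr\circ f)_*\O_\Sigma$ or $\pr_*F$.

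We use the determinant construction of \cite{KM}. Away from finitely many points, $G$ is an $R$-flat sheaf whose closed fibre is pure of dimension 1. There it is locally resolved by a square matrix, and the determinants of these matrices form a section of the line bundle $\det G$. By Hartogs' theorem the section extends over $\cS_R$. On the closed fibre it cuts out the divisor of our stable map or pair, so its zero locus is a relative effective Cartier divisor. Proposition \ref{NL} now gives $w=0$ in $R$.
\end{proof}

\section{The correspondence}\label{corr}

\subsection{Pardon's theorem}
For the moment let $\cX\to\mathcal B$ be any separated holomorphic submersion of relative dimension 3 over a reduced analytic space. It need not be proper. Let $\mathcal M\to\mathcal Z$ be its relative moduli spaces, as above. The standard relative obstruction theory embeds the intrinsic normal cone $\mathfrak C_{\mathcal M/\mathcal B}$ in a vector bundle stack $\mathfrak E$, compatibly with base change.

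Let $Y\subset\mathcal B$ be a closed subset which is an oriented topological manifold with a real analytic triangulation. Specialise $[Y]$ to $\mathfrak C_{\mathcal M/\mathcal B}|_Y$ by deformation to the normal cone, push forward to $\mathfrak E|_Y$, and apply the Thom isomorphism. This gives a Borel-Moore class
$$
[\mathcal M|_Y]^{vir}\in H^{BM}_{\dim Y}(\mathcal M|_Y).
$$
It is the relative virtual class of \cite[Appendix A]{Par}, evaluated on $[Y]$.

\begin{theorem}[{Pardon \cite[Theorem 1.7]{Par}}]\label{pardon}
Suppose the fibres of $\cX\to\mathcal B$ have trivial canonical bundle, and let $\Gamma\in H^*_c(\mathcal Z|_Y)$. Write $\mathcal M=\mathcal P_n$ for stable pairs and $\mathcal M=\mathcal M^\bullet_g$ for stable maps. Then
$$
\sum_nq^n\int_{[\mathcal P_n|_Y]^{vir}}\Gamma
$$
is a rational function of $q$, and under $-q=e^{iu}$ it equals $\sum_gu^{2g-2}\int_{[\mathcal M_g^\bullet|_Y]^{vir}}\Gamma$.
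\end{theorem}

Pardon states this for all classes in his Grothendieck group of semi-Fano 1-cycles. By Poincar\'e duality on $Y$, the class $\Gamma$ defines such a class over a finite subcomplex of $Y$.\footnote{We use the theorem in the complex analytic generality in which it is stated, with the same analytic moduli spaces and obstruction theories; see \cite[Remark 1.8]{Par} for a discussion of these foundations.}

\subsection{Identifying the virtual cycles}\label{ident}
Return to the family of Section \ref{twistor}, so that $\mathcal B=A\times W\times\PP^d$. Let $A_+\subset A$ be the subset where all coordinates are real and nonnegative. We orient it by the homeomorphism
$$
\nu\colon A_+\To\R^I,\qquad\nu_\alpha:=a_\alpha-a'_\alpha,
$$
and take $Y:=A_+\times W\times\PP^d$. On $A_+$, the index $\alpha$ is active if and only if $\nu_\alpha\ge0$, and then $a_\alpha=\nu_\alpha$.

By Proposition \ref{iso}, the space $M_+:=M_\Omega\cap(M^{(d)}\times A_+)$ is open in both $\mathcal M|_Y$ and $M^{(d)}\times A_+$.

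\begin{proposition}\label{cycles}
The classes $[\mathcal M|_Y]^{vir}$ and $[M^{(d)}]^{red}\times[A_+]$ have the same restriction to $M_+$.
\end{proposition}

\begin{proof}
We work over $M_\Omega$, suppress pullbacks, and drop the superscript $(d)$ from $C$ and $E_i$. By Proposition \ref{iso} the morphism $M_\Omega\to\mathcal B$ is the restriction to an open set of the product of the three maps
$$
M^{(d)}\To\PP^d,\qquad A=A,\qquad\{0\}\hookrightarrow W.
$$
Its deformation to the normal cone is therefore that of $M^{(d)}\to\PP^d$ multiplied by $A\times W$, with the coordinate on $W$ rescaled by the deformation parameter. So
$$
\mathfrak C_{\mathcal M/\mathcal B}=[C/E_0]\times A\times W,
$$
and $[Y]$ specialises to the product of the fundamental classes of $[C/E_0]$, $A_+$ and $W$.

The universal object over $M_\Omega$ lies in the trivial part \eqref{central} of the family, so $\mathfrak E=[E_1/E_0]$. The embedding $\mathfrak C_{\mathcal M/\mathcal B}\hookrightarrow\mathfrak E$ is the restriction of a linear map on the intrinsic normal sheaf. By base change to $w=0$, it is the sum of the standard embedding $[C/E_0]\subset[E_1/E_0]$ and some linear map $W\to[E_1/E_0]$ over $M_\Omega$.

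Locally the latter lifts to $E_1$, and the lifts form a torsor under $\mathrm{Hom}(W,E_0)$. A partition of unity gives a global continuous linear lift $\kappa\colon W\to E_1$. Pulling back along $E_1\to\mathfrak E$, our embedding becomes the closed topological embedding
$$
\psi\colon C\oplus W\hookrightarrow E_1,\qquad(c,w)\longmapsto c+\kappa(w).
$$
Thus on $M_+$ the virtual class is the cap product of the Thom class of $E_1$ with $\psi_*\big([C\oplus W]\times[A_+]\big)$.

Since $\psi$ commutes with scalars, it extends to an embedding of projective completions
$$
\PP(C\oplus W\oplus\O)\hookrightarrow\PP(E_1\oplus\O)
$$
which preserves $\zeta:=c_1(\O(1))$. The Thom class extends over $\PP(E_1\oplus\O)$ as the top Chern class $\sum_ic_i(E_1)\zeta^{\rk E_1-i}$ of the universal quotient bundle. Cap this with $[\PP(C\oplus W\oplus\O)]\times[A_+]$ and push down to $M_+$. By the definition of Segre classes we get
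$$
\big\{c(E_1)\cap s(C\oplus W)\big\}_{d+r}\times[A_+],
$$
because $C\oplus W$ has dimension $\rk E_1+d+r$. Finally $s(C\oplus W)=s(C)$, as $W$ is a trivial bundle. Comparing with \eqref{segred} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\gamma$ has degree $2e$. Choose $d$ and $\tilde\gamma$ as in Proposition \ref{detor}. Lift $\tilde\gamma$ to a class with supports in a compact set $\tilde K\subset Z^{(d)}$, and carry out Section \ref{twistor} for $K:=\div(\tilde K)$.

As the $U_\alpha$ cover $K$, there is a continuous map $\rho\colon H\to\R^I$ such that $\rho_\alpha<0$ outside $U_\alpha$, while at each point of $K$ some $\rho_\alpha$ is positive. We claim that
\begin{equation}\label{graph}
D\in K,\quad a\in A_+,\quad\nu(a)=\rho(D)\quad\Longrightarrow\quad(D,a)\in\Omega.
\end{equation}
If $\alpha$ is active then $\rho_\alpha(D)\ge0$, so $D\in U_\alpha$. The $a_\alpha$ are nonnegative and not all zero. So $\Phi(D,a)/\sum a_\alpha$ is a convex combination of operators at distance less than 1 from the identity, and is invertible. This proves \eqref{graph}.

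Let $\tau\in H^{|I|}(\R^I,\R^I\setminus0)$ be the orientation class. On $Z^{(d)}\times A_+$ consider
$$
\Gamma:=\tilde\gamma\cup(\nu-\rho\circ\div)^*\tau.
$$
It is supported on the compact set $\{(z,a)\colon z\in\tilde K,\ \nu(a)=\rho(\div z)\}$, which lies in $Z_\Omega$ by \eqref{graph}. Since $Z_\Omega\subset\mathcal Z$ is open, $\Gamma$ extends by zero to a class in $H^*_c(\mathcal Z|_Y)$. By Proposition \ref{cycles},
$$
\int_{[\mathcal M|_Y]^{vir}}\Gamma\ =\ \int_{[M^{(d)}]^{red}\times[A_+]}\Gamma\ =\ \int_{[M^{(d)}]^{red}}\tilde\gamma.
$$
For the second equality, use $\nu-\rho\circ\div$ to identify $M^{(d)}\times A_+$ with $M^{(d)}\times\R^I$, and integrate over $\R^I$.

By Proposition \ref{detor}, the right hand side is $t^{r-e}\sR^\bullet_{g,\beta}(\gamma)$ or $t^{r-e}\sP_{n,\beta}(\gamma)$. Neither $\cX$ nor $\Gamma$ depends on the choice of $M$, so Theorem \ref{pardon} completes the proof.
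\end{proof}

\subsection{Connected curves}\label{connsec}
Let $\sR_{g,\beta}(\gamma)$ be the contribution of connected domains to $\sR^\bullet_{g,\beta}(\gamma)$ when $l=1$. These are the Gromov-Witten invariants used in \cite{KT1}. A disconnected curve is reduced once, rather than once for each component, so the usual logarithm has to be modified.

Let $\sP^{[j]}_{n,\beta}(\gamma)$ be the contribution to $\sP_{n,\beta}(\gamma)$, for $l=j$, of the pairs which are nonzero on every copy of $K_S$. In other words it is the reduced residue invariant of the part over $H^\circ$ of
$$
\bigsqcup\ P_{n_1}(K_S,\beta_1)\times\cdots\times P_{n_j}(K_S,\beta_j),
$$
where $\sum n_i=n$, $\sum\beta_i=\beta$ and all $\beta_i\ne0$. In particular $\sP^{[1]}_{n,\beta}$ is the reduced stable pair invariant of $K_S$.

\begin{theorem}\label{conn}
Each series $\sum_n\sP^{[j]}_{n,\beta}(\gamma)q^n$ is rational, and under $-q=e^{iu}$,
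$$
\sum_g\sR_{g,\beta}(\gamma)\,u^{2g-2}\ =\ \sum_{j\ge1}\frac{(-1)^{j-1}}j\sum_n\sP^{[j]}_{n,\beta}(\gamma)\,q^n.
$$
Suppose that $r>0$ and that no $0\ne\sigma\in V$ vanishes on any component of any $D\in H$. Then only the term $j=1$ contributes.
\end{theorem}

By Lemma \ref{all}, the condition on components holds if \eqref{c2} holds for all effective classes $0<\beta'\le\beta$.

\begin{proof}
We let $l$ vary in Theorem \ref{main}. Over the stable maps to $K_S$ with $k$ connected components, those to $X$ form an \'etale cover of degree $l^k$, compatibly with $E^\bullet$, $\theta$ and $\div$. So the Gromov-Witten series of $X$ is a polynomial in $l$, whose linear coefficient is the connected series of $K_S$.

The stable pair invariants of $X$ are $\sum_j\binom lj\sP^{[j]}_{n,\beta}(\gamma)$, where $j$ is bounded by the degree of $\beta$. Rationality follows by induction on $j$. The coefficient of $l$ in $\binom lj$ is $(-1)^{j-1}/j$, which gives the formula.

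For the last claim, let $j\ge2$. Lemma \ref{surj} applies to each factor separately, so the cosections of the factors give an invariant surjection $\Ob\to W^{\oplus j}\otimes\O$, whose components add up to $\theta$. On the fixed locus the cone therefore lies in a proper subbundle of $E_1^{red}$ with trivial quotient. So the reduced class is zero.
\end{proof}

\section{Counting nodal curves}\label{nodal}

Now take $V=H^0(K_S)$ and $l=1$. Let $L$ be a line bundle with $c_1(L)=\beta$, fix $\delta\ge0$, and set $m:=\chi(L)-1-\delta$.

\subsection{Universal polynomials}
Let $L^{[n]}$ be the tautological bundle on the Hilbert scheme of points $S^{[n]}$, and $\eta$ the hyperplane class of $\PP^\delta$. Put
$$
J_n:=\int_{S^{[n]}\times\PP^\delta}c_n\big(L^{[n]}(1)\big)\,\frac{c(T_{S^{[n]}})\,(1+\eta)^{\chi(L)}}{c\big(L^{[n]}(1)\big)}\,,
$$
and define integers $N_{\delta,k}$ by
\begin{equation}\label{N}
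\sum_{n\ge0}(-1)^{\delta+n}J_n\,q^n=\sum_{k\ge0}N_{\delta,k}\,q^k(1+q)^{2h-2k-2}.
\end{equation}
By \cite[Section 3]{KT2} the $J_n$ are universal polynomials in $\beta^2,\ \beta.c_1(S),\ c_1(S)^2$ and $c_2(S)$. Hence so are the $N_{\delta,k}$. Let $T_\delta$ be G\"ottsche's polynomial in the same four numbers. It counts the $\delta$-nodal curves in a general $\PP^\delta\subset|L|$ when $L$ is $\delta$-very ample \cite{KST}.

The argument for the next lemma is that of \cite[Theorem 5.4]{KT1}.

\begin{lemma}\label{poly}
We have $N_{\delta,\delta}=T_\delta$, and $N_{\delta,k}=0$ for $k>\delta$.
\end{lemma}

\begin{proof}
Fix $k\ge\delta$. A universal polynomial is determined by its values on pairs $(S,L)$ with $L$ sufficiently ample, so we consider only those. Let $\mathcal D\to\PP^j$ be the universal curve over a general $\PP^j\subset|L|$, where $j\le\delta$. For $n\le k$ the relative Hilbert scheme $\Hilb^n(\mathcal D/\PP^j)$ is the zero locus of a transverse section of $L^{[n]}(1)$ on $S^{[n]}\times\PP^j$ \cite[Section 4]{KST}. The expansion
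$$
(1+\eta)^{\chi(L)}=\sum_{i\ge0}\binom{m+i-1}i\eta^i(1+\eta)^{\delta-i+1}
$$
therefore expresses $J_n$ in terms of topological Euler characteristics:
$$
J_n=\sum_{i=0}^\delta\binom{m+i-1}i\,e\big(\Hilb^n(\mathcal D/\PP^{\delta-i})\big),\qquad n\le k.
$$
By \cite[Section 3]{KST} there are integers $n_{j,i}$, with $n_{j,j}=T_j$, such that
$$
\sum_{n\ge0}e\big(\Hilb^n(\mathcal D/\PP^j)\big)q^n=\sum_{i=0}^jn_{j,i}\,q^i(1-q)^{2h-2i-2}.
$$
Replace $q$ by $-q$ and compare with \eqref{N} modulo $q^{k+1}$. This gives $N_{\delta,k}=0$ if $k>\delta$, and $N_{\delta,\delta}=n_{\delta,\delta}$.
\end{proof}

\subsection{Linear systems of reduced curves}
Assume \eqref{c1} and $m\ge0$. Let $\Lambda\subset|L|$ be a linear subsystem of codimension $m$, all of whose members are reduced. A 2-form vanishing on the support of one of them gives a section of $K_S\otimes L^{-1}$, so is zero by \eqref{c1}. Thus $\Lambda\subset H^\circ$.

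The class of the point $L\in\Pic_\beta(S)$ pulls back to a class on $H$ with supports in $|L|$. Multiplying by the Thom class of $\Lambda\subset|L|$ gives a class with supports in $\Lambda$, and so an element
$$
\gamma_\Lambda\in H_c^{b_1(S)+2m}(H^\circ).
$$
By \cite[Section 4]{KT1}, its image in $H^*(H)$ is the product of $m$ point insertions with the insertions of an oriented integral basis of $H_1(S)/\mathrm{torsion}$. These are the insertions with which Kool and Thomas define virtual Severi degrees.

\begin{theorem}\label{gott}
Suppose that $\beta$ satisfies \eqref{c1}, and that $\Lambda\subset|L|$ is a linear system of reduced curves, of codimension $\chi(L)-1-\delta$. Then
$$
\sum_g\sR^\bullet_{g,\beta}(\gamma_\Lambda)\,u^{2g-2}\ =\ t^{h-\delta-1+\beta.c_1(S)}\sum_{k=0}^\delta N_{\delta,k}\,\big(2\sin(u/2)\big)^{2h-2k-2}.
$$
In particular, the reduced Gromov-Witten invariant of $S$ in genus $h-\delta$ is G\"ottsche's polynomial:
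$$
\int_{[\Mb^\bullet_{h-\delta}(S,\beta)]^{red}}\div^*\gamma_\Lambda\ =\ T_\delta.
$$
If the members of $\Lambda$ are irreducible, the same formulae hold for connected invariants.
\end{theorem}

\begin{proof}
A $T$-fixed stable pair is supported set theoretically on the zero section. If its divisor is reduced then, by purity, so is its scheme theoretic support, and the pair lies on $S$. So by \cite[Proposition 3.4]{KT1}, over the open set of reduced curves $P_n^T$ is the moduli space of stable pairs on $S$. This open set contains the support of $\gamma_\Lambda$. Therefore $\sP_{n,\beta}(\gamma_\Lambda)$ is the reduced residue invariant of $S$ with the above insertions.

These invariants are computed in \cite[Section 3]{KT2}.\footnote{There \eqref{c1} is assumed for all line bundles in $\Pic_\beta(S)$, effective or not. In our case all are effective: $h^2=0$ generically and $\chi(L)\ge1$, so $h^0\ge1$ everywhere by semicontinuity.} They vanish for $n<1-h$, and
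$$
\sP_{1-h+n,\beta}(\gamma_\Lambda)=(-1)^{\delta+n}J_n\,t^{h-\delta-1+\beta.c_1(S)},\qquad n\ge0.
$$
Under $-q=e^{iu}$ we have $q^{-1}(1+q)^2=(2\sin(u/2))^2$. So the first formula follows from Theorem \ref{main}, \eqref{N} and Lemma \ref{poly}.

By \cite[Proposition 3.2]{KT1}, the $T$-fixed stable maps are those to $S$, and $N^{vir}=R\pi_*f^*K_S$ with weight 1, where $\pi$ is the projection of the universal curve. In genus $h-\delta$ the real dimension of the reduced class equals the degree of $\gamma_\Lambda$. So only the leading term $t^{h-\delta-1+\beta.c_1(S)}$ of $1/e(N^{vir})$ contributes. Taking the coefficient of $u^{2h-2\delta-2}$ gives the second formula.

Finally, a stable map whose divisor is reduced and irreducible has connected domain.
\end{proof}

If $L$ is $\delta$-very ample and $H^1(L)=0$, we can take $\Lambda$ to be a general $\PP^\delta\subset|L|$ by \cite[Proposition 2.1]{KST}. Then $T_\delta$ is the classical Severi degree. If $L$ is $(2\delta+1)$-very ample, the members of $\Lambda$ are also irreducible \cite[Proposition 5.1]{KT1}. In that case Theorem \ref{gott} shows that the two definitions of BPS invariants in \cite[Section 5.2]{KT1} agree in every genus.

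\begin{remark}
On $\PP^2$ the nonreduced curves of degree $k\ge2$ have codimension $2k-1$. So Theorem \ref{gott} applies for $\delta\le2k-2$, which is the range obtained for Severi degrees by Kleiman and Shende \cite{KS}. The conclusion can fail as soon as nonreduced curves are unavoidable. For $k=2$ and $\delta=3$ we have $T_3=-32$. But a stable map of degree 2 has at most two connected components, so there is none of genus $h-\delta=-3$.
\end{remark}

\end{document}
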